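\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}

\newcommand{\Am}{\mathcal A}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\SSS}{\mathcal S}
\newcommand{\TT}{\mathcal T}
\newcommand{\bdy}{\partial}
\newcommand{\area}{\operatorname{Area}}

\title{The Isotopy Problem for Heegaard Surfaces in Hyperbolic 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We give an algorithm that decides whether two Heegaard surfaces in a closed hyperbolic 3-manifold are isotopic. The manifold may be Haken, and the surfaces may be weakly reducible or stabilized. It follows that the splittings of each genus can be listed without repetition, and that the least genus of a common stabilization can be computed.
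\end{abstract}

\maketitle

\section{Introduction}

Suppose $H_0$ and $H_1$ are Heegaard surfaces of genus $g$ in a closed hyperbolic 3-manifold $M$. If they are isotopic then an exhaustive search will eventually find an isotopy. The difficulty is to know when to stop looking. A minimal surface of genus at most $g$ in $M$ has area less than $4\pi g$, so one expects that any isotopy can be pulled tight until its area is bounded. Surfaces of bounded area come in finitely many shapes, provided they have no thin necks. A Heegaard surface, however, can hide all of its topology in thin necks, and these may be very long and tangled. Fortunately, a surface with thin necks on both sides falls apart into surfaces of smaller genus. Our guiding principle is that each stretch of a well-chosen isotopy either is visible at a fixed scale, or takes place in lower genus.

In \cite{barriers} Bachman showed that a sufficiently complicated gluing is a barrier to topologically minimal surfaces of low genus. In \cite{stab} he used the cases of index at most two to tell Heegaard splittings of such manifolds apart, even after several stabilizations. Behind that work lies the classification problem: given a 3-manifold, list its Heegaard splittings with no isotopy class repeated. For atoroidal manifolds Li showed that there are finitely many splittings of each genus \cite{li:07}, and gave an algorithm to find the Heegaard genus \cite{li:11}. These results do not say when two splittings are the same. Colding, Gabai and Ketover \cite{cgk} solved the classification problem for irreducible splittings of non-Haken hyperbolic manifolds, where every such splitting is strongly irreducible. A preprint of Johnson \cite{johnson} treats manifolds with boundary that carry a suitable angled ideal triangulation. To our knowledge the problem has remained open for closed Haken hyperbolic manifolds, and for stabilized splittings of non-Haken ones. Our main result is Theorem \ref{t:Main}, which says that {\it isotopy of Heegaard surfaces is decidable in every closed hyperbolic 3-manifold}, with no hypothesis on the surfaces.

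The proof is by induction on $g$, and runs as follows. A weak reduction of a genus $g$ splitting produces a generalized Heegaard splitting whose thick surfaces have smaller genus. Its thin surfaces may be compressible and its pieces may contain essential tori, so the induction does not apply to it directly. In Section \ref{s:Reduction} we show that it nevertheless determines a component of a finite graph $\SSS$, built from incompressible surfaces alone. This component does not change when one of the two reducing disks is replaced by another. By induction, $\SSS$ can be computed.

In Section \ref{s:Area} we use min-max theory to bound the areas in a 2-parameter family of surfaces, and compare the family with a randomly placed cell decomposition. Each surface then either is one of finitely many standard surfaces, or has a compression inside a cell. In Section \ref{s:Main} we apply this to a family of sweepouts joining $H_0$ to $H_1$. Between the compressions on one side and those on the other runs a path that consists of standard surfaces and weak reductions. The weak reductions may be arbitrarily complicated, but $\SSS$ accounts for all of them. Hence $H_0$ and $H_1$ are isotopic exactly when they lie in the same component of a finite graph that we can construct.

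The induction requires us to prove Theorem \ref{t:Main} more generally, for atoroidal manifolds whose boundary is incompressible and contains no tori. Manifolds that contain incompressible tori are not covered, and we make no claim about running time. In Corollary \ref{c:Consequences} we deduce algorithms that decide whether a splitting is stabilized, whether it is strongly irreducible, and whether two splittings are homeomorphic. We also compute the stable genus of any pair.

Bounding the area of an isotopy by a 2-parameter min-max argument, and then following a path between the two kinds of compressions, is the method of \cite{cgk}. The idea that a sequence of weak reductions and their inverses can be simplified until its thin surfaces are incompressible is Bachman's \cite{gordon}, and the proof of Lemma \ref{l:CompressibleBdy} follows \cite{TopIndexI}. The new point is a way to carry the argument of \cite{cgk} through weak reductions of unbounded complexity.

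\section{Generalized Heegaard splittings.}

In this section we fix terminology and collect the facts we need about generalized Heegaard splittings. All 3-manifolds are compact and orientable. Unless we say otherwise, a {\it surface} is closed, embedded in the interior, and transversely oriented, and isotopies respect this orientation. The genus $g(\Sigma)$ of a disconnected surface is the sum of the genera of its components.

\begin{dfn}
A connected 3-manifold $X$ is {\it admissible} if it is irreducible, its boundary is incompressible (possibly empty), and $\pi_1(X)$ is infinite with no $\mathbb Z \times \mathbb Z$ subgroup.
\end{dfn}

By geometrization, the closed admissible manifolds are the closed hyperbolic ones. If an admissible manifold is cut along an incompressible surface then each piece is admissible. No admissible manifold has a Heegaard splitting of genus less than two.

A Heegaard splitting $V \cup_H W$ is a decomposition into two compression bodies, with $H$ oriented from $V$ to $W$. We allow spheres in $\bdy_-V$ and $\bdy_-W$. A compression body is {\it trivial} if it is a product. A {\it stabilization} of $H$ is the result of stabilizing zero or more times; it is determined up to isotopy by $H$ and its genus.

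\begin{dfn}
A {\it generalized Heegaard splitting} (GHS) $G$ of a connected 3-manifold consists of a {\it thin} surface $F$, and a Heegaard splitting $V_Y \cup_{H_Y} W_Y$ of each {\it piece} $Y$ of the manifold cut along $F$. The surfaces $H_Y$ are {\it thick}. We require that
\begin{enumerate}
\item the transverse orientation of $F$ points out of the $W_Y$ and into the $V_Y$, and
\item the directed graph dual to $F$ has no directed cycles.
\end{enumerate}
\end{dfn}

A GHS has an {\it amalgamation} $\Am(G)$, which is a Heegaard splitting. It is well defined up to isotopy, may be formed in stages, and is stabilized when a thick surface is stabilized. See \cite{schultens}, \cite[Section 3]{lackenby} and \cite{stab}. Its genus is given by
\begin{equation}
\label{e:Genus}
g(\Am(G))-1=\sum_Y \big(g(H_Y)-1\big)-\sum_{F_0} \big(g(F_0)-1\big),
\end{equation}
where $F_0$ runs over the components of $F$.

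To {\it refine} $G$ is to replace some $H_Y$ by a GHS of $Y$ whose amalgamation is $H_Y$. For example, disjoint collections of disks $\mathbf D \subset V_Y$ and $\mathbf E \subset W_Y$ with boundary on $H_Y$ determine a refinement. Its new thick surfaces are the components of $H_Y/\mathbf D$ and $H_Y/\mathbf E$, and its new thin surface is $H_Y/(\mathbf D \cup \mathbf E)$. Here the slash denotes surgery.

A GHS is {\it clean} if it has no thin spheres. In an admissible manifold each thin sphere bounds a unique ball. To {\it clean} $G$, erase everything in the outermost of these balls and add each ball to the adjacent compression body. Splittings of a ball are standard \cite{waldhausen1}, so $\Am(G)$ is a stabilization of the amalgamation of the result.

\begin{dfn}
There are two {\it moves} on a clean GHS $G$.
\begin{enumerate}
\item A {\it weak reduction} of $H_Y$ is a pair $(D,E)$ of disjoint compressions, with $D \subset V_Y$ and $E \subset W_Y$. The result of the move, $G/(D,E)$, is obtained by refining along $D$ and $E$, and then cleaning.
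\item Suppose a compression body of $G$ is a product between a thick surface and a component of the thin surface. A {\it consolidation} erases these two surfaces. This does not change $\Am(G)$.
\end{enumerate}
Two weak reductions of the same surface are {\it linked} if they are joined by a sequence of weak reductions in which consecutive terms share a disk, up to isotopy.
\end{dfn}

The {\it complexity} of $G$ is the non-increasing list of the genera of its thick surfaces. The lexicographic order on such lists is a well-ordering. We say $G'$ is {\it below} $G$ if it has smaller complexity and $\Am(G)$ is a stabilization of $\Am(G')$. The result of a move on $G$ is below $G$.

\begin{lem}
\label{l:Count}
Let $G$ be a clean GHS of a manifold with no boundary spheres, and $J$ a thick surface of $G$. Then $g(\Am(G)) \ge g(J)$. If $G$ admits no consolidation and has $m$ thin components, then $g(\Am(G)) \ge g(J)+m/2$.
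\end{lem}

\begin{proof}
Order the pieces linearly, compatibly with the dual graph, and let $Y_0$ be the piece containing $J$. Each thin component is adjacent to two pieces. Charge it to the later one if that piece comes after $Y_0$, and to the earlier one otherwise. Nothing is charged to $Y_0$. The components $F_1,\dots,F_k$ charged to another piece $Y$ lie in the negative boundary of a single compression body. By Equation \ref{e:Genus}, $g(\Am(G))-g(J)$ is the sum over $Y \ne Y_0$ of
\[g(H_Y)-1-\sum_{i=1}^k \big(g(F_i)-1\big).\]
Since $g(H_Y) \ge \max\{1,\sum g(F_i)\}$, this term is at least $\max\{0,k-1\}$. When $k=1$ it vanishes only if the compression body is $F_1 \times I$. So if there is no consolidation, each term is at least $k/2$.
\end{proof}

\begin{lem}
\label{l:TrivialRefinement}
Let $G$ be a clean GHS of an admissible manifold. Suppose $H_Y$ is refined to a GHS $R$ of $Y$ which has a thick surface $J$ with $g(J)=g(H_Y)$. Then $G$ is recovered from this refinement by cleaning and consolidating.
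\end{lem}

\begin{proof}
The thin spheres of $R$ are separating. Cutting along them expresses $H_Y$ as a connected sum of amalgamations of clean GHSs. By Lemma \ref{l:Count} the summand that involves $J$ has genus at least $g(H_Y)$. So the other summands are genus zero splittings of $S^3$, and cleaning simply discards them. Now consolidate inside $Y$ for as long as possible. This changes neither the amalgamation nor the largest genus of a thick surface in $Y$. By Lemma \ref{l:Count}, no thin surface remains in the interior of $Y$.
\end{proof}

The next lemma is a form of Bachman's theorem that a manifold with a topologically minimal Heegaard surface has incompressible boundary \cite{TopIndexI}. We include a proof, since we must allow $Y$ to be reducible.

\begin{lem}
\label{l:CompressibleBdy}
Suppose $Y=V \cup_H W$, where neither $V$ nor $W$ is trivial, and $\bdy Y$ is compressible and contains no spheres. Then $H$ has a weak reduction, and any two weak reductions of $H$ are linked.
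\end{lem}

\begin{proof}
The first assertion is due to Casson and Gordon \cite{cg:87}. Let $(D,E)$ and $(D',E')$ be weak reductions. By outermost arc surgery, any two compressions in a compression body are joined by a sequence of compressions, each disjoint from the next. So there is a cyclic sequence $\Delta_1,\dots,\Delta_r$ of compressions, each disjoint from the next, which passes from $D$ to $E$, continues in $W$ to $E'$, passes to $D'$, and returns in $V$ to $D$.

Let $P_c$, for $c \in [0,1]$, be parallel compressions for $\bdy Y$ that fill a thin product region. Suppose $H'$ is isotopic to $H$ and transverse to $P_c$. Some loop of $H' \cap P_c$ is essential on $H'$. Otherwise we could surger $P_c$ to a compression for $\bdy Y$ inside a compression body. A loop that is innermost on $P_c$ among the essential ones bounds a compression for $H'$.

For each $i$ choose an isotopy $\psi^i_t$, supported near $\Delta_i$, which shrinks $\Delta_i$ so that $\psi^i_1(\Delta_i)$ misses every $P_c$. Consecutive isotopies have disjoint supports. Cover the unit circle by a cyclic chain of overlapping arcs $I_i$. Choose functions $a_i:S^1 \to [0,1]$ with $a_i=1$ on $I_i$, so that only consecutive ones have overlapping supports. For a point $z$ of the unit disk with polar coordinates $(t,\theta)$, let $\psi_z$ be the composition of the maps $\psi^i_{ta_i(\theta)}$.

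Triangulate the disk finely. Label the boundary vertices by $\Delta_1,\dots,\Delta_r$ in order, using $\Delta_i$ only on $I_i$. For each interior vertex $v$ choose $c$ so that $P_c$ is transverse to $\psi_z(H)$ for all $z$ in the star of $v$. Label $v$ by a compression whose boundary is a loop of $\psi_v(H) \cap P_c$. Pulled back to $H$, the labels of adjacent vertices have disjoint boundaries, up to isotopy. Call an edge {\it mixed} if its labels lie on opposite sides of $H$. Each triangle has zero or two mixed edges, and only two boundary edges are mixed. These two are thus joined by a chain of triangles meeting along mixed edges. This chain links $(D,E)$ to $(D',E')$.
\end{proof}

\section{Weak reductions and incompressible surfaces.}
\label{s:Reduction}

In this section we show that a GHS can be simplified until its thin surface is incompressible, and we control the ambiguity in doing so. Fix an admissible manifold $X$. All GHSs here are clean unless we say otherwise.

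\begin{lem}
\label{l:ThinIncompressible}
Suppose a GHS of $X$ admits no consolidation. If its thin surface is compressible then some piece has compressible boundary. The thick surface of any such piece has a weak reduction, and all of its weak reductions are linked. In particular, a GHS that admits no moves has incompressible thin surface.
\end{lem}

\begin{proof}
The first assertion is an innermost disk argument. Let $Y$ be a piece with compressible boundary. Suppose one of its compression bodies is trivial. As there is no consolidation, the negative boundary of this product lies in $\bdy X$. Then $Y$ is a compression body with incompressible positive boundary, hence a product, which is a contradiction. So Lemma \ref{l:CompressibleBdy} applies.
\end{proof}

\begin{lem}
\label{l:Linked}
Suppose $(D,E)$ and $(D',E')$ are linked weak reductions of a thick surface $H$ of $G$. Then $G/(D,E)$ and $G/(D',E')$ are joined by a sequence of moves and inverse moves, through GHSs that are all below $G$.
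\end{lem}

\begin{proof}
By symmetry we may assume $E=E'$. Surgering $D$ along an outermost subdisk of $D'$ gives a compression that misses $D$ and $E$, and meets $D'$ in fewer arcs. So we may also assume $D \cap D'=\emptyset$. Let $G'$ be obtained by refining $G$ along $D \cup D'$ and $E$, and cleaning. By symmetry it suffices to join $G/(D,E)$ to $G'$.

Let $R$ be the refinement of $G$ in which $H$ is replaced by the following surfaces, in this order:
\[H/(D \cup D'),\quad H/(D \cup D' \cup E),\quad H/(D \cup E),\quad H/(D \cup E),\quad H/E.\]
The first, third and fifth are thick, and the other two are thin. The third and fourth cobound a product. Every component of these surfaces has smaller genus than $H$. Let $R'$ be the result of cleaning $R$.

The GHS $R'$ is obtained from $G'$ by refining the components of $H/E$ and cleaning. Each component of $H/E$ survives as a thick surface of its refinement. By Lemma \ref{l:TrivialRefinement}, applied to one component at a time, $R'$ consolidates to $G'$.

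The GHS $R'$ is also obtained from $G/(D,E)$ by refining each component $J$ of $H/D$ along those of $D'$ and $E$ that are incident to it, and cleaning. (Components that were erased by an earlier cleaning are ignored.) If $\bdy D'$ and $\bdy E$ are both essential loops on $J$ then this step is a weak reduction. Otherwise the refinement has a thick surface with the genus of $J$, and by Lemma \ref{l:TrivialRefinement} the step is undone by consolidations.

In every GHS that occurs, $H$ has been replaced by surfaces of smaller genus and no other thick surface has been added. Hence all of them are below $G$.
\end{proof}

\begin{lem}
\label{l:Commute}
Consider two moves on $G$ that are not weak reductions of the same thick surface. Then there is a GHS that is obtained from each of the two results by at most one move.
\end{lem}

\begin{proof}
Weak reductions of different thick surfaces take place in different pieces, and may be performed in either order. A consolidation erases a thick surface that has no weak reduction, and only enlarges the remaining compression bodies. So it too commutes with any weak reduction. In these cases the cleaning after one move may erase the site of the other, and then that other move has no effect on the final result.

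Now consider two consolidations. If the two products share a boundary surface then the results are isotopic. Otherwise each product is untouched by the consolidation of the other, and the moves commute.
\end{proof}

Fix $g \ge 2$. Let $\GG$ be the set of isotopy classes of GHSs $G$ of $X$ such that $g(\Am(G)) \le g$ and every thick surface has genus less than $g$. Anything below an element of $\GG$ is in $\GG$. So is anything below a Heegaard splitting of genus $g$. For $G \in \GG$, let $\Am_g(G)$ denote the genus $g$ stabilization of $\Am(G)$. Moves do not change $\Am_g(G)$.

\begin{dfn}
The graph $\SSS$ is defined as follows.
\begin{enumerate}
\item Its vertices are the elements of $\GG$ whose thin surface is incompressible and has at most $4g$ components.
\item There is an edge from $G$ to $G'$ if $G'$ is obtained from $G$ by replacing some $H_Y$ with a GHS $R$ of $Y$, where $H_Y$ is a stabilization of $\Am(R)$.
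\end{enumerate}
We write $[G]$ for the component of $\SSS$ that contains $G$. The splitting $\Am_g(G)$ depends only on $[G]$.
\end{dfn}

\begin{thm}
\label{t:Phi}
There is a function $\Phi:\GG \to \pi_0(\SSS)$ that is unchanged by moves, and satisfies $\Phi(G)=[G]$ for every vertex $G$ of $\SSS$. If $(D,E)$ and $(D',E')$ are linked weak reductions of a genus $g$ splitting $H$ of $X$, then the GHSs they determine have the same image under $\Phi$.
\end{thm}

\begin{proof}
The last assertion follows from the first and Lemma \ref{l:Linked}. We construct $\Phi$ by induction on complexity, as in Newman's lemma \cite{newman}. Let $G \in \GG$, and assume $\Phi$ has been defined, with the required properties, on all elements of smaller complexity.

Suppose $G$ admits no moves. By Lemmas \ref{l:Count} and \ref{l:ThinIncompressible} it is a vertex of $\SSS$, and we set $\Phi(G)=[G]$. Otherwise we must show that $\Phi$ takes a single value on the results of all moves on $G$, and that this value is $[G]$ if $G$ is a vertex of $\SSS$. We then define $\Phi(G)$ to be this value.

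\medskip
\noindent {\it Case 1. $G$ admits a consolidation.} Let $G'$ be its result. By Lemma \ref{l:Commute}, the result of any other move has the value $\Phi(G')$. If $G$ is a vertex of $\SSS$ then so is $G'$, and they are adjacent. Hence $\Phi(G')=[G']=[G]$.

\medskip
\noindent {\it Case 2. There is no consolidation, and the thin surface is compressible.} Then $G$ is not a vertex of $\SSS$. By Lemma \ref{l:ThinIncompressible} some thick surface has weak reductions, and they are all linked. By Lemma \ref{l:Linked} their results have a common value. By Lemma \ref{l:Commute}, a weak reduction of any other thick surface gives this value as well.

\medskip
\noindent {\it Case 3. There is no consolidation, and the thin surface is incompressible.} By Lemma \ref{l:Count} there are at most $2g$ thin components, so $G$ is a vertex of $\SSS$. Let $G'$ be the result of a weak reduction of some $H_Y$. The piece $Y$ is admissible, so the cleaning takes place inside $Y$. Continue to perform moves on the resulting GHS of $Y$ until none is possible. These are also moves in $X$. The final GHS $R$ of $Y$ has incompressible thin surface with at most $2g$ components, and $H_Y$ is a stabilization of $\Am(R)$. Thus we have passed from $G'$ to a vertex $G''$ of $\SSS$ that is adjacent to $G$. We conclude $\Phi(G')=\Phi(G'')=[G'']=[G]$.
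\end{proof}

\section{Families of surfaces of bounded area.}
\label{s:Area}

In this section we replace a family of surfaces by finite combinatorial data. Let $X$ be admissible. By hyperbolization, $X$ has a metric with sectional curvature at most $-1$ and strictly convex boundary. (If $\bdy X \ne \emptyset$, take a smooth convex neighborhood of the core of a convex cocompact structure.) Fix such a metric. Let $K=[0,1]^k$, where $k \le 2$.

We need the following consequence of min-max theory. Compare Lemma 2.3 of \cite{cgk}.

\begin{thm}
\label{t:MinMax}
Let $\{\Sigma_z\}_{z \in K}$ be a smooth family of surfaces of genus $h$ in $X$, with area at most $A_0$ for $z \in \bdy K$. Then the family is isotopic, relative to $\bdy K$, to one in which every surface has area at most $\max\{A_0,4\pi h\}+1$.
\end{thm}

\begin{proof}
Let $\omega$ be the infimum, over all isotopic families, of the largest area in the family. Suppose $\omega>A_0$. The Simon--Smith theorem says that $\omega=\sum m_i \area(\Gamma_i)$, where the $\Gamma_i$ are connected, closed, embedded minimal surfaces and the $m_i$ are positive integers. See \cite{cdl}, and \cite{cgk} for several parameters. By Ketover's genus bound \cite{ketover},
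\[\sum_{\text{orientable}} m_i\, g(\Gamma_i)+\frac12 \sum_{\text{non-orientable}} m_i \big(g(\Gamma_i)-1\big) \le h,\]
where the genus of a non-orientable surface is its number of cross-caps. When $k=0$ the same conclusions are given by \cite{msy}. The Gauss--Bonnet theorem gives $\area(\Gamma_i) \le -2\pi\chi(\Gamma_i)$, and so $\omega \le 4\pi h$.

The min-max theorem is usually stated for closed manifolds. Convex boundary is treated in Theorem 2.1 of \cite{mn}, by an argument that does not depend on the number of parameters. There is a flow that pushes a collar of $\bdy X$ inward and increases the area of no surface. Apply it for a time that depends on $z$ and vanishes on $\bdy K$. This gives a minimizing sequence of families in which the surfaces of nearly maximal area stay a definite distance from $\bdy X$. The rest of the proof deforms only these surfaces, by isotopies supported near them.
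\end{proof}

\begin{dfn}
A {\it wall system} is a collection of smooth functions $t_1,\dots,t_n$ on $X$ with the following property. For each $c \in [0,1]^n$ the level sets $\{t_i=c_i\}$ are regular, are in general position with each other and $\bdy X$, and cut $X$ into cells. Their union is a {\it simple arrangement}. An {\it arrangement} is a union of one, two or three simple arrangements with no level set in common. The 3-cells of an arrangement are its {\it chambers}.
\end{dfn}

There are wall systems with arbitrarily small chambers. Take the barycentric coordinates of a fine triangulation, smooth them, and rescale a short interval of values around $1/5$ to be $[0,1]$. Adding parallel copies of the walls only creates cells that are products of old cells with intervals. Hence every arrangement is a cell decomposition. For a given wall system there are just three arrangements up to isotopy, according to the number of copies.

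Let $\Sigma$ be a surface transverse to an arrangement $\BB$. Its {\it weight} is the number of points in which it meets the edges of $\BB$. Its {\it pattern} is the collection of transversely oriented arcs in which it meets the faces; loops in faces are ignored. Up to isotopy there are finitely many patterns of each weight. A pattern $p$ determines a surface, by spanning each of its loops on the boundary of each chamber with a disk. Let $S(p)$ be the union of the non-sphere components of this surface. A pattern on $\BB$ {\it restricts} to a pattern on any arrangement $\BB' \subset \BB$.

Shrink each chamber of $\BB$ slightly, and let $\CC(\Sigma,\BB)$ be the set of loops in which $\Sigma$ meets the boundaries of the resulting balls. Suppose $\BB' \subset \BB$. If we shrink the chambers of $\BB'$ much less than those of $\BB$, then
\begin{equation}
\label{e:Disjoint}
\CC(\Sigma,\BB') \mbox{ is disjoint from } \CC(\Sigma,\BB).
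\end{equation}
We say $\BB$ {\it resolves} $\Sigma$ if every loop in $\Sigma \setminus \BB$ is null-homotopic in $\Sigma$. If $\BB'$ resolves $\Sigma$ then so does $\BB$.

\begin{lem}
\label{l:Resolve}
Let $\Sigma$ be a Heegaard surface or an incompressible surface in $X$, transverse to $\BB$, with pattern $p$.
\begin{enumerate}
\item If $\BB$ does not resolve $\Sigma$, then some loop of $\CC(\Sigma,\BB)$ bounds a compression for $\Sigma$.
\item If $\BB$ resolves $\Sigma$, then $\Sigma$ is isotopic to $S(p)$. For all $\BB' \subset \BB$, the isotopy carries the essential loops of $\CC(\Sigma,\BB')$ to loops of $\CC(S(p),\BB')$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose some loop of $\CC(\Sigma,\BB)$ is essential on $\Sigma$. Then $\BB$ does not resolve $\Sigma$, and an essential loop that is innermost on its sphere bounds a compression.

Now suppose all of these loops are inessential. Surger $\Sigma$ along them, using disks in the spheres, innermost first. Each surgery splits off a sphere. Since $X$ is irreducible and no component of $\Sigma$ lies in a ball, the union of the non-sphere components changes by an isotopy. This isotopy fixes the essential loops that miss $\CC(\Sigma,\BB)$. At the end we have the surface determined by $p$, some spheres that come from loops in faces, and some closed surfaces inside chambers. These last lie in balls, so they are spheres as well. Hence $\BB$ resolves $\Sigma$, and $\Sigma$ is isotopic to $S(p)$. The final assertion follows from (\ref{e:Disjoint}).
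\end{proof}

Let $L \ge 1$ be a Lipschitz constant for all of the $t_i$, and put
\[\epsilon=\frac{1}{2000\,nL},\qquad w(A)=1000\,n^2L^2A.\]
A disk is {\it small} if its diameter is less than $\epsilon$. Note that $\epsilon$ does not depend on any area bound.

\begin{lem}
\label{l:Discretize}
Let $\{\Sigma_z\}_{z \in K}$ be a smooth family of surfaces of area at most $A$. Suppose that for some of the points $z \in K$ a small disk $D_z$ has been chosen. Then there are arbitrarily fine triangulations of $K$, with a simple arrangement $\BB_v$ for each vertex $v$, such that the following hold. For a simplex $\tau$ write $\BB_\tau=\bigcup_{v \in \tau}\BB_v$. Then for each $k$-simplex $\sigma$,
\begin{enumerate}
\item $\BB_\sigma$ is an arrangement, and for all $z \in \sigma$ the surface $\Sigma_z$ is transverse to it and has weight at most $w(A)$, and
\item if $z$ is the barycenter of a face of $\sigma$ and $D_z$ is defined, then $D_z$ misses $\BB_\sigma$.
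\end{enumerate}
\end{lem}

\begin{proof}
Choose $k+1$ points of $[0,1]^n$ independently and uniformly at random. Almost surely they define an arrangement. Fix $z$. By Sard's theorem this arrangement is almost surely transverse to $\Sigma_z$. By the area formula, applied to the map $(t_i,t_j):\Sigma_z \to \mathbb R^2$,
\[\int_0^1\!\!\int_0^1 \big|\Sigma_z \cap \{t_i=a\} \cap \{t_j=b\}\big|\,da\,db \le L^2A.\]
So the expected weight is at most $5n^2L^2A$. The weight thus exceeds $w(A)$ with probability at most $1/200$.

Among the choices that give a transverse arrangement of weight at most $w(A)$, take a compact set of measure at least $99/100$. These choices remain good for all parameters in a neighborhood of $z$. As $K$ is compact, it follows that (1) fails with probability at most $1/100$ on any sufficiently small subset $\sigma$ of $K$.

Take a fine standard triangulation of $K$, in which each $k$-simplex meets at most $12$ others. Choose all of the $\BB_v$ independently at random. A small disk meets a random level set of $t_i$ with probability at most $L\epsilon$. A simplex has at most $7$ faces and its arrangement has at most $3n$ level sets, so (2) fails with probability at most $21nL\epsilon$. Hence each $\sigma$ fails with probability less than $1/40$. This event depends only on the choices at the vertices of $\sigma$, so it is independent of the events for all simplices disjoint from $\sigma$. Since $13e/40<1$, the Lov\'asz Local Lemma \cite[Corollary 5.1.2]{as} gives a choice for which no simplex fails.
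\end{proof}

Our algorithms must compute $w(A)$, so we explain how the smooth data are found. The metric, a wall system, and a handle structure on a compression body are each given by finitely many smooth maps, subject to open conditions. We may realize $X$ as a semialgebraic submanifold of Euclidean space. By polynomial approximation, these maps can then be taken semialgebraic, with algebraic coefficients. Such data can be enumerated. The conditions on their values and derivatives are decidable, and the sets they define can be triangulated effectively \cite{bpr}. A topological condition, such as agreement with a given triangulated surface, is confirmed when it holds by a search through subdivisions. Thus an exhaustive search finds the data, together with upper bounds for Lipschitz constants and areas.

We will also use the standard normal surface algorithms that recognize incompressible surfaces, compressing curves and compression bodies (see \cite{matveev}). When two surfaces or GHSs are isotopic, an isotopy can be found by exhaustive search.

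As a first application we recover the facts we need about incompressible surfaces.

\begin{cor}
\label{c:Incompressible}
Given $X$ and $h$, one can decide whether two incompressible surfaces of genus $h$ are isotopic, and produce a finite list that contains one from each isotopy class.
\end{cor}

\begin{proof}
By Lemma \ref{l:Resolve}, an incompressible surface is resolved by every arrangement transverse to it. Apply Theorem \ref{t:MinMax} and Lemma \ref{l:Discretize} with $k=0$. We see that every such surface is isotopic to some $S(p)$, where $p$ has weight at most $w(4\pi h+1)$. This gives a finite list, possibly with repetitions.

Given $F_0$ and $F_1$, choose a wall system for which both are transverse to all arrangements. Then each has a well-defined pattern on a simple arrangement. Let $A$ exceed $4\pi h+1$ and $\area(F_i)+1$. Form the finite graph whose vertices are the patterns $p$ of weight at most $w(A)$ with $S(p)$ incompressible, and whose edges are given by restriction. Adjacent patterns determine isotopic surfaces. Conversely, if $F_0$ and $F_1$ are isotopic, then Theorem \ref{t:MinMax} and Lemma \ref{l:Discretize} with $k=1$ give a path between their patterns. This decides isotopy, and lets us delete the repetitions.
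\end{proof}

\section{The isotopy problem.}
\label{s:Main}

We begin with the step of the proof that uses the induction.

\begin{lem}
\label{l:ComputeS}
Suppose that in every admissible manifold we can list the Heegaard splittings of each genus less than $g$, and decide isotopy between them. Then for each admissible $X$ the graph $\SSS$ is finite, and both $\SSS$ and $\Phi$ can be computed.
\end{lem}

\begin{proof}
The thin surface of a vertex of $\SSS$ has at most $4g$ components, each of genus less than $g$. By Corollary \ref{c:Incompressible} we can list the possibilities. The pieces are admissible, so we can list the possible thick surfaces. Equation \ref{e:Genus} tells us which of the resulting GHSs lie in $\GG$.

We must decide when two of these are isotopic. By Corollary \ref{c:Incompressible} we may assume they have the same thin surface $F$. Suppose first that some piece is not a product. We claim the two GHSs are isotopic if and only if their thick surfaces are isotopic in each piece, which we can decide. This is clear if $F=\emptyset$. Otherwise, let $\psi$ be a diffeomorphism isotopic to the identity, with $\psi(F)=F$. It has a lift to the universal cover that commutes with $\pi_1(X)$ and preserves each boundary component. The lift induces an equivariant automorphism of the Bass--Serre tree of $F$. A vertex whose piece is not a product is the only fixed point of its stabilizer, so the automorphism fixes it. It also fixes each vertex whose piece meets $\bdy X$. These vertices span the tree, so the automorphism is the identity. Hence $\psi$ preserves each piece $Y$, and induces an inner automorphism of $\pi_1(Y)$. As $\psi$ preserves orientation, $\psi|Y$ is isotopic to the identity \cite[Theorem 7.1]{waldhausen2}. The claim follows.

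Now suppose every piece is a product. Then $X$ is a product or a surface bundle, and $F$ is a union of fibers. By \cite{st:93}, a splitting of a piece is determined by its genus and the partition of its boundary. So we need only compare these data in order, up to a cyclic rotation in the case of a bundle.

We now have the vertices of $\SSS$, without repetition. To find the edges that end at $G'$, consider each way to amalgamate some of the pieces of $G'$ into one, and then stabilize the new thick surface. If the result is a vertex of $\SSS$, identify it in the list by searching for an isotopy. Finally, to compute $\Phi(G)$, search for a sequence of moves that takes $G$ to a vertex of $\SSS$. One exists by Lemmas \ref{l:Count} and \ref{l:ThinIncompressible}.
\end{proof}

Call a Heegaard splitting {\it non-trivial} if neither compression body is trivial. We refer to the compressions on its two sides as $V$-disks and $W$-disks. Given a wall system, we say a Heegaard surface is {\it $V$-safe} if every essential simple loop on it that misses some arrangement bounds a $V$-disk. We define {\it $W$-safe} in the same way.

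In the next lemma $K$ is the square. Two opposite corners $a$ and $b$ divide $\bdy K$ into a {\it lower} and an {\it upper} arc.

\begin{lem}
\label{l:Square}
Given non-trivial Heegaard splittings $H_0$ and $H_1$ of an admissible manifold $X$, one can compute a wall system and a number $A_0$ with the following properties.
\begin{enumerate}
\item Every arrangement is transverse to $H_0$ and $H_1$, and resolves both.
\item If $H_0$ and $H_1$ are isotopic, then there is a smooth family $\{\Sigma_z\}_{z \in K}$ with $\Sigma_a=H_0$ and $\Sigma_b=H_1$, whose areas on $\bdy K$ are at most $A_0$. Each surface on the lower arc is $V$-safe or has a small $V$-disk. Each surface on the upper arc is $W$-safe or has a small $W$-disk. Near $a$ and $b$ the surfaces on these arcs are safe.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V_i$ and $W_i$ be the sides of $H_i$. Write $V_0$ as a collar of $\bdy_-V_0$ (or a ball, if $V_0$ is a handlebody) with 1-handles attached. Let $D$ be the co-core of the first 1-handle, and $N_0$ the middle third of that handle. Let $N$ be a neighborhood of $N_0$ that meets $H_0$ in an annulus with core $\bdy D$.

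We shrink $V_0$ in two stages. First we narrow $N_0$ until $D$ is small. Then, keeping $D$ small, we narrow all of the handles and the collar or ball, so that $V_0$ becomes a thin neighborhood of a spine. In the coordinates of the handles these motions are rescalings. So we can compute a bound on the areas that does not depend on $\epsilon$, or on how thin the neighborhood becomes. Do the same for $W_0$, $V_1$ and $W_1$. Let $A_0$ exceed these four bounds and $\area(\bdy X)+1$.

Choose a wall system so fine that each chamber meets each $H_i$ in a subset of a disk of $H_i$. We also require that a chamber which meets one of the four sets $N_0$ lies in the corresponding set $N$. After perturbing the functions $t_i$ and passing to a shorter interval of values, (1) holds. During the first stage of the shrinking of $V_0$, an essential simple loop that lies in a chamber must lie in $N$, and so is isotopic to $\bdy D$. These surfaces are therefore $V$-safe. The same applies to the other three compression bodies.

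Now suppose $\psi_s$ is an ambient isotopy, fixed near $\bdy X$, that carries $H_0$ to $H_1$. We define the lower arc in four steps. Shrink $V_0$ to a very thin neighborhood of its spine. Carry this neighborhood along by $\psi_s$, to a neighborhood of some spine of $V_1$. Move that spine to the chosen spine of $V_1$ by isotopies and edge slides within $V_1$, as is always possible (see \cite{sss}). Then reverse the shrinking of $V_1$. If the neighborhoods are thin enough, then throughout the two middle steps the area is at most $\area(\bdy X)+1$, and some edge has a small meridian disk.

This path is homotopic, relative to its ends, to the path $\psi_s(H_0)$ followed by a loop of surfaces in $V_1$ parallel to $H_1$. The space of such surfaces is simply connected. Indeed, the contractible space of collars of $H_1$ in $V_1$ fibers over it. The fiber is the group of diffeomorphisms of $H_1 \times I$ fixing $H_1 \times \{0\}$, which is connected \cite{waldhausen2}. So the lower arc is homotopic to $\psi_s(H_0)$. Define the upper arc in the same way, using $W_0$ and $W_1$. The two arcs are homotopic, and so they extend to a family over $K$.
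\end{proof}

\begin{thm}
\label{t:Main}
There are algorithms which, given a triangulated admissible manifold $X$ and an integer $g$,
\begin{enumerate}
\item decide whether two genus $g$ Heegaard splittings of $X$ are isotopic, and
\item produce a finite list that contains exactly one genus $g$ Heegaard splitting from each isotopy class.
\end{enumerate}
In particular, this holds for every closed orientable hyperbolic 3-manifold.
\end{thm}

\begin{proof}
We induct on $g$, for all admissible manifolds at once. There is nothing to prove if $g<2$. By Lemma \ref{l:ComputeS} we may assume that $\SSS$ and $\Phi$ can be computed. If a splitting of $X$ has a trivial compression body then $X$ is a product and the splitting is its middle level, with one of the two orientations. We can recognize this case, so we consider only non-trivial splittings.

Let $H_0$ and $H_1$ be given. Compute the wall system and the number $A_0$ of Lemma \ref{l:Square}, and let $A=\max\{A_0,4\pi g\}+1$. We define a finite graph $\TT$. It has two kinds of vertices:
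\begin{itemize}
\item the patterns $p$ of weight at most $w(A)$, on any of the three arrangements, for which $S(p)$ is a Heegaard surface of genus $g$, and
\item the components of $\SSS$.
\end{itemize}
It also has two kinds of edges:
\begin{itemize}
\item Two patterns are joined if one is a restriction of the other.
\item Let $p$ be a pattern on $\BB$. Suppose $S(p)$ has a weak reduction $(D,E)$, where $\bdy D$ and $\bdy E$ are isotopic to loops of $\CC(S(p),\BB')$ and $\CC(S(p),\BB'')$, for some arrangements $\BB',\BB'' \subset \BB$. Then $p$ is joined to $\Phi(S(p)/(D,E))$.
\end{itemize}
For each $p$ there are only finitely many pairs of loops to examine. By Theorem \ref{t:Phi}, each pair gives at most one edge for each assignment of sides. So $\TT$ can be computed.

The pattern $p_i$ of $H_i$ on a simple arrangement does not depend on the levels chosen. By Lemma \ref{l:Resolve}, $S(p_i)$ is isotopic to $H_i$. Enlarging $A$ if necessary, we may assume $p_0$ and $p_1$ are vertices of $\TT$. We claim that $H_0$ and $H_1$ are isotopic if and only if $p_0$ and $p_1$ lie in the same component of $\TT$.

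Each vertex of $\TT$ determines a genus $g$ splitting, namely $S(p)$ or $\Am_g(G)$. An edge of the second kind preserves its isotopy class. Suppose $p'$ is a restriction of $p$. Then $S(p')$ is obtained from $S(p)$ by surgering and discarding components. Both surfaces are connected of genus $g$, so every surgery on the component that survives is along an inessential loop. Hence they are isotopic. This proves one direction of the claim.

Now suppose $H_0$ and $H_1$ are isotopic. Take the family of Lemma \ref{l:Square}. By Theorem \ref{t:MinMax} we may assume all of its areas are at most $A$. At each point $z$ of the lower arc where $\Sigma_z$ is not $V$-safe, choose a small $V$-disk $D_z$. Choose small $W$-disks on the upper arc in the same way. Apply Lemma \ref{l:Discretize}, with a triangulation so fine that no triangle contains both kinds of points. As $K$ is contractible, we can identify the isotopy classes of loops on all of the $\Sigma_z$. As $z$ moves within a triangle $\sigma$, the pair $(\Sigma_z,\BB_\sigma)$ changes only by an isotopy.

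We label the vertices of the barycentric subdivision $K'$. Let $z$ be the barycenter of a simplex $\tau$. If $\BB_\tau$ resolves $\Sigma_z$ then we call $z$ {\it resolved}, and label it by the pattern of $\Sigma_z$ on $\BB_\tau$. By Lemma \ref{l:Resolve} this is a vertex of $\TT$. Otherwise we label $z$ by a compression. If $D_z$ is defined then we use $D_z$. (It misses $\BB_\tau$, so such a point is never resolved.) In all other cases we use a compression whose boundary lies in $\CC(\Sigma_z,\BB_\tau)$, given by Lemma \ref{l:Resolve}. By safety, we can take this to be a $V$-disk on the lower arc and a $W$-disk on the upper arc. The corners $a$ and $b$ are resolved, with labels $p_0$ and $p_1$.

Call an edge of $K'$ {\it mixed} if one end is labelled by a $V$-disk and the other by a $W$-disk. The boundaries of these disks are disjoint. If neither is a disk $D_z$ then this is (\ref{e:Disjoint}). Otherwise exactly one is. That disk misses $\BB_\sigma$, for any triangle $\sigma$ containing the edge, while the other loop may be taken arbitrarily close to $\BB_\sigma$. So a mixed edge gives a weak reduction. Applying $\Phi$, it too determines a vertex of $\TT$.

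Let $u:K \to [-1,1]$ be linear on each simplex of $K'$. We give it the value $0$ at resolved vertices, $-1$ at vertices labelled by $V$-disks, and $1$ at vertices labelled by $W$-disks. Then $u \le 0$ on the lower arc and $u \ge 0$ on the upper arc. It follows that $a$ and $b$ lie in the same component of $u^{-1}(0)$. For otherwise some arc that misses $u^{-1}(0)$ would separate them, and $u$ would be negative at one end of this arc and positive at the other.

In each triangle of $K'$, the set $u^{-1}(0)$ is the convex hull of the resolved vertices and the midpoints of the mixed edges. Hence there is a sequence of resolved vertices and mixed edges, running from $a$ to $b$, in which consecutive terms lie in a common triangle of $K'$. The vertices of such a triangle are the barycenters of simplices $\tau_0 \subset \tau_1 \subset \tau_2$. There are three possibilities for the two terms.

\medskip
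\noindent {\it Two resolved vertices.} One pattern is a restriction of the other, so they are adjacent in $\TT$.

\medskip
\noindent {\it Two mixed edges.} The two weak reductions share a disk. By Theorem \ref{t:Phi} they determine the same vertex of $\TT$.

\medskip
\noindent {\it A resolved vertex and a mixed edge.} If an arrangement resolves a surface then so does any larger one. Hence the resolved vertex is the barycenter of $\tau_2$. Let $p$ be its pattern. Neither disk on the mixed edge is a disk $D_z$, since that would be a compression missing $\BB_{\tau_2}$. So their boundaries lie in $\CC(\Sigma_z,\BB_{\tau_0})$ and $\CC(\Sigma_z,\BB_{\tau_1})$. By Lemma \ref{l:Resolve}, this weak reduction is isotopic to one of those used to define the edges at $p$. So the two vertices of $\TT$ are adjacent.

\medskip
Thus $p_0$ and $p_1$ are joined by a path in $\TT$. This proves the claim, and with it (1).

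To prove (2), fix any wall system and let $A=\max\{\area(\bdy X)+1,4\pi g\}+1$. Let $H$ be a non-trivial splitting of genus $g$. A sweepout gives a path of surfaces isotopic to $H$, whose ends bound thin neighborhoods of spines of the two sides. These ends have area at most $\area(\bdy X)+1$. The first has a small $V$-disk and the last has a small $W$-disk. Apply Theorem \ref{t:MinMax} and Lemma \ref{l:Discretize} with $k=1$, and label the vertices as above. There must be a resolved vertex or a mixed edge. Hence $H$ is isotopic either to some $S(p)$ of weight at most $w(A)$, or to $\Am_g(G)$ for some vertex $G$ of $\SSS$. We can list all genus $g$ Heegaard splittings of these two forms, and remove the repetitions by (1).
\end{proof}

To decide isotopy of unoriented Heegaard surfaces, apply the theorem twice, once for each orientation of $H_1$.

\begin{cor}
\label{c:Consequences}
There are algorithms which, given Heegaard splittings $H_0$ and $H_1$ of a closed orientable hyperbolic 3-manifold $M$,
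\begin{enumerate}
\item compute the least genus of a common stabilization of $H_0$ and $H_1$,
\item decide whether $H_0$ is stabilized,
\item decide whether $H_0$ is strongly irreducible, and
\item decide whether some homeomorphism of $M$ carries $H_0$ to $H_1$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), compare the stabilizations of $H_0$ and $H_1$ in each genus in turn. The process stops by the Reidemeister--Singer theorem. Now let $g$ be the genus of $H_0$. For (2), compare $H_0$ with the stabilization of each splitting of genus $g-1$.

For (3), we claim $H_0$ has a weak reduction if and only if it is isotopic to $\Am_g(G)$ for some vertex $G$ of $\SSS$. One direction is given by Theorem \ref{t:Phi}. For the other, consolidate $G$ as far as possible. If $\Am(G)$ has genus less than $g$ then $H_0$ is stabilized, and so has a weak reduction. Otherwise the thin surface is non-empty, with non-trivial compression bodies on both sides. The tubes added on its two sides in forming $\Am(G)$ then have disjoint meridian disks, and these give a weak reduction.

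For (4), the mapping class group of $M$ is ${\rm Out}(\pi_1(M))$ by \cite{gmt}. Generators for this group can be computed \cite{dg}, and homeomorphisms that realize them can be found by search. They permute the finite list of genus $g$ splittings, and by Theorem \ref{t:Main} we can compute the orbit of $H_0$.
\end{proof}

\end{document}
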